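\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{mainclly}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}

\title[Metric entropy of convex billiards and surfaces]{Positive metric entropy for smooth convex billiards and convex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every ellipse is a $C^\infty$ limit of smooth, positively curved billiard tables with positive metric entropy. We also prove that the round metric on the two-sphere is a $C^\infty$ limit of Riemannian metrics whose geodesic flows have positive metric entropy. In particular, both kinds of systems can be chaotic on a set of positive Liouville measure while the curvature is smooth and everywhere positive.
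\end{abstract}

\maketitle

\section{Introduction}

A conservative system may have horseshoes and still be regular along almost every orbit. The invariant that detects chaos on a set of positive volume is the {\it metric entropy} $h_m$, the Kolmogorov--Sinai entropy of the invariant volume $m$. It can be read from the Lyapunov exponents. If $T$ is a smooth area preserving diffeomorphism of a compact surface, the {\it top Lyapunov exponent}
$$
\chi(z,T)=\lim_{n\to\infty}\frac1n\log\|DT^n(z)\|
$$
exists almost everywhere, and Pesin's formula \cite{P,KS} states that $h_m(T)=\int\chi\,dm$. The same formula holds for the geodesic flow of a closed surface. So $h_m>0$ exactly when $\chi>0$ on a set of positive measure.

Our main result is that this happens for some smooth convex billiards. The stadium of Bunimovich \cite{Bu} is convex and has positive metric entropy, but its boundary is only $C^1$ and contains segments. Later convex examples, such as those in \cite{W,BZZ}, also have corners or jumps of curvature. Gutkin's survey \cite{G} asks for a strictly convex $C^1$ table, and for a convex $C^2$ table, with positive metric entropy. Near an ellipse one can split the separatrices \cite{DR}, but this gives only topological entropy. To our knowledge both questions have remained open.

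We now give the statement. A {\it table} is a convex plane domain whose boundary is $C^\infty$ and has positive curvature. Equivalently, its support function $h$ is $C^\infty$ and $h+h''>0$. We compare tables through their support functions. The billiard map is a smooth diffeomorphism of a closed annulus, and $m$ is the Liouville measure.

\begin{mainthm}\label{A}
Given an ellipse, $k\geq2$ and $\eps>0$, there is a table $\eps$-close to it in the $C^k$ topology whose billiard map has positive metric entropy. If the ellipse is not a circle, the two boundaries can be taken to coincide outside an arc of length $\eps$.
\end{mainthm}

The chaotic set that we construct is very small, and our tables are not analytic. We do not know whether an analytic table can have positive metric entropy.

There is a parallel problem for geodesic flows. Donnay \cite{D} and Burns and Gerber \cite{BG} found metrics on $S^2$ with positive metric entropy, using regions of negative curvature. Knieper and Weiss \cite{KW} obtained positive topological entropy in positive curvature. Burago and Ivanov \cite{BI} obtained positive metric entropy for Finsler metrics close to a round one. Whether a Riemannian metric of positive curvature can have positive metric entropy is an old question; see \cite{BM}. The same method answers it.

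\begin{mainthm}\label{B}
Every $C^\infty$ neighborhood of the round metric on $S^2$ contains a Riemannian metric whose geodesic flow has positive entropy with respect to the Liouville measure.
\end{mainthm}

\begin{mainclly}\label{C}
There is a closed $C^\infty$ convex surface in $\R^3$, of positive curvature, whose geodesic flow has positive metric entropy.
\end{mainclly}

Our starting point is the {\it snake perturbation} of Newhouse \cite{N}, in the form used by Catalan \cite{C} (see also \cite{BCF}). In \cite{C}, one shear $(x,y)\mapsto(x,y+\phi(x))$ makes two invariant manifolds of a saddle coincide along a disc. A second, oscillating shear is then applied there. Its amplitude is exponentially small in the time spent near the saddle, and the saddle magnifies it into a horseshoe. Both shears are functions of the position alone, so they are perturbations of the kind that a mirror or a lens can produce. We use snakes in both roles: to act on a saddle connection, and to glue curves together.

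To get metric entropy instead of a horseshoe, we follow the plan of Berger and Turaev's proof of Herman's conjecture \cite{BT}. They start from a chaotic island of Przytycki's type \cite{Pr}, show that it survives as long as its boundary does, and repair the boundary by shears. They then realize the result near a homoclinic band, using ideas from \cite{T,GST}. See \cite{MT} for recent work on such bands, and \cite{Cal} for high order tangencies in billiards. The perturbations of \cite{BT} range over all area preserving maps, and we do not have this freedom. A mirror acts on every ray that meets it, and it is only approximately a shear, while the boundary of the island has to be repaired exactly. Proposition \ref{glue}, which does this, is the main new step.

In Section 2 we deduce Theorem \ref{A} from four propositions. Section 3 contains the proofs of Theorem \ref{B} and Corollary \ref{C}. Propositions \ref{island} and \ref{words} are proved in Section 4, Proposition \ref{glue} in Section 5, and Proposition \ref{rescale} in Section 6.

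\section{Proof of Theorem \ref{A}}

Theorem \ref{A} comes from two statements. One produces positive exponents for a class of plane maps, and the other finds this class inside the billiard.

We write $|f|_k$ for the supremum of the $k$-th derivative of $f$, and $\|f\|_k=\max_{i\le k}|f|_i$. Let $\cV_k(R)$ be the set of $C^\infty$ functions $V$ supported in $[-R,R]$ with $\|V\|_k\le R$. Convergence of maps means $C^\infty$ convergence on compact sets, with domains that exhaust the space. Area preserving maps are assumed to preserve orientation. Put
$$
U(x,y)=(x+y,y),\qquad S_V(x,y)=(x,y+V'(x)).
$$
We call $S_V$ the {\it snake} of $V$. It is the time-one map of the Hamiltonian $V(x)$. The next definition describes how a true mirror depends on its profile.

\begin{definition}\label{family}
A {\rm snake family} of range $R$ is a pair of smooth maps $\cK(z,a,b)\in\R^2$ and $\cQ(z,a,b)\in\R$, defined for $z$ in a plane domain and $|a|,|b|\le R$, such that $\cK(z,0,0)=z$ and the following holds for all $V\in\cV_2(R)$.
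\begin{itemize}
\item The map $q\mapsto\cQ(z,V(q),V'(q))$ is a contraction. If $q$ is its fixed point, the formula $K_V(z)=\cK(z,V(q),V'(q))$ defines an area preserving embedding.
\item $K_V$ is {\rm exact}: if $\cQ(z,0,0)\notin\operatorname{supp}V$ at both endpoints $z$ of a path $\gamma$, so that $K_V$ fixes them, then $\gamma$ and $K_V\gamma$ enclose zero signed area.
\end{itemize}
\end{definition}

The {\it standard family} is $\cK=(x,y+b)$, $\cQ=x$, for which $K_V=S_V$. Conjugating a snake family by an area preserving embedding of a disc gives a snake family. A sequence of families {\it converges} if the pairs $(\cK,\cQ)$ converge and the ranges tend to infinity.

\begin{theorem}\label{plane}
Let $U_N$ be area preserving maps converging to $U$, and let $K_{N,V}$ be given by snake families converging to the standard one. For every $k\ge3$ there is $R>0$ such that, for all large $N$, some $V\in\cV_k(R)$ has the following property. An iterate of $K_{N,V}U_N$ preserves a compact region $\Sigma$, whose orbit stays in $[-R,R]^2$, and has positive top exponent almost everywhere on $\Sigma$.
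\end{theorem}

\begin{theorem}\label{ellipse}
For a non-circular ellipse there are $U_N$ and $K_{N,V}$ as above, with $N$ odd, such that the following holds for all $k\ge2$, $R>0$, $\eps>0$ and all large $N$. Each $V\in\cV_k(R)$ determines a table that is $\eps$-close to the ellipse in $C^k$ and agrees with it outside an arc of length $\eps$. In suitable local coordinates, in which $m$ is a multiple of area, its billiard map $T$ satisfies
$$
T^N=K_{N,V}U_N\quad\text{on }[-R,R]^2.
$$
\end{theorem}

These two results give a table with $\chi>0$ on a set of positive measure. Since a circle is a limit of non-circular ellipses, Theorem \ref{A} follows from Pesin's formula.

\subsection{Proof of Theorem \ref{plane}}

We use three propositions, whose proofs are left to Sections 4 and 5. The first provides the island.

\begin{proposition}\label{island}
There are a compactly supported area preserving $C^\infty$ diffeomorphism $F$ of $\R^2$ and a compact region $\Sigma$, bounded by four smooth closed curves, with the following properties. The map $F$ preserves $\Sigma$ and each component of $\Gamma=\partial\Sigma$. Every smooth area preserving diffeomorphism $G:\Sigma\to\Sigma$ that is $C^2$ close enough to $F|\Sigma$ has positive top exponent almost everywhere.
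\end{proposition}

A {\it word} is a composition $S_{V_l}U\cdots S_{V_1}U$, with $l\geq1$ and $V_i\in C^\infty(\R)$.

\begin{proposition}\label{words}
The words form a group. It contains $U$, every $S_V$ and $SL(2,\R)$, and hence the Hamiltonian flow of every function of a linear form. Every area preserving $C^\infty$ diffeomorphism of $\R^2$ is a limit of words.
\end{proposition}

A word close to $F$ need not preserve $\Sigma$. The third proposition repairs this. Fix a closed round disc $D$ whose interior contains $\Sigma$ and the support of $F$.

\begin{proposition}\label{glue}
Given $k\ge3$, there are area preserving diffeomorphisms $\Phi_1,\dots,\Phi_m$ of $\R^2$, compact intervals $I_1,\dots,I_m$, and powers of linear forms $H_1,\dots,H_d$ with the following property. For $\xi\in\R^d$, let $\Psi_\xi$ be the composition of the time-$\xi_i$ maps of the Hamiltonians $H_i$. Let $\eps_0>0$, and suppose that, in the $C^\infty$ topology on a neighborhood of $D$:
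\begin{itemize}
\item $G_\xi$, $|\xi|\le1$, is a continuous family of area preserving embeddings, uniformly close enough to $\Psi_\xi F$;
\item for each $j$, $K_{j,\psi}$ is a snake family of large range, close enough to the family $\Phi_j^{-1}S_\psi\Phi_j$.
\end{itemize}
Then there are $\xi$ and $C^\infty$ functions $\psi_j$ supported in $I_j$, with $|\xi|\le\eps_0$ and $\|\psi_j\|_k\le\eps_0$, such that $K_{m,\psi_m}\cdots K_{1,\psi_1}G_\xi$ maps each component of $\Gamma$ onto itself.
\end{proposition}

Choose $\eps_0\le1$ so small that, for close enough data, this composition is as $C^2$ close to $F$ as Proposition \ref{island} requires. Choose words $W_0,W_1,\dots,W_m$ very close to $F,\Phi_1,\dots,\Phi_m$, and consider
\begin{equation}\label{loop}
(W_m^{-1}S_{\psi_m}W_m)\cdots(W_1^{-1}S_{\psi_1}W_1)\,\Psi_\xi W_0 .
\end{equation}
Writing $S_{\psi_j}=(S_{\psi_j}U)U^{-1}$, we see that \eqref{loop} is a word $S_{V_l}U\cdots S_{V_1}U$. Each $\psi_j$ is one of the $V_i$, with $1<i<l$. The other $V_i$ are fixed or depend affinely on $\xi$.

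We now place all the $V_i$ side by side in a single function. Fix a disc $D'$ containing a neighborhood of $D$. Take $\rho$ so large that $I_j\subset(-\rho,\rho)$ and all partial products of the word send $D'$ into $\{|z|<\rho\}$, whenever $|\xi|\le1$ and $\|\psi_j\|_1\le1$. Let $\zeta$ be a bump function equal to $1$ on $[-\rho,\rho]$ and supported in $[-2\rho,2\rho]$. Put
$$
X_i=5\rho i\ \ (1\le i\le l),\quad X_0=X_l,\qquad Y_i=X_{i+1}-X_i\ \ (0\le i<l),\quad Y_l=Y_0 .
$$
Define $V$ by
$$
V(X_i+x)=\zeta(x)\bigl(V_i(x)+(Y_i-Y_{i-1})x\bigr),\qquad |x|\le2\rho,\quad 1\le i\le l,
$$
and let $V=0$ elsewhere. Along the orbits considered, $S_VU$ sends $(X_{i-1},Y_{i-1})+z$ to $(X_i,Y_i)+S_{V_i}Uz$. So $(S_VU)^l$ is the map \eqref{loop} in coordinates centered at $(X_0,Y_0)$. Since $Y_i=Y_{i-1}$ for $1<i<l$, in the window of $\psi_j$ the function $V$ is just a translate of $\psi_j$. Fix $R$ so that these orbits lie in the interior of $[-R,R]^2$, and $V\in\cV_k(R)$ whenever $|\xi|\le1$ and $\|\psi_j\|_k\le1$.

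Next replace $S_VU$ by $K_{N,V}U_N$. The map $K_{N,V}$ depends only on the values of $V$ near the first coordinate of the point. Hence, for large $N$,
$$
(K_{N,V}U_N)^l=T_mK_mT_{m-1}\cdots T_1K_1T_0,
$$
where $K_j$ is the snake of $\psi_j$ in its window, no $T_j$ depends on the $\psi$'s, and only $T_0$ depends on $\xi$. With $Q_j=T_m\cdots T_j$, this map equals
$$
(Q_mK_mQ_m^{-1})\cdots(Q_1K_1Q_1^{-1})\,Q_0 .
$$
As $N\to\infty$, the map $Q_0$ tends to $\Psi_\xi W_0$, uniformly in $\xi$, and the family $Q_jK_jQ_j^{-1}$ tends to $W_j^{-1}S_{\psi_j}W_j$. So Proposition \ref{glue} applies for all large $N$. It gives $V\in\cV_k(R)$ for which $(K_{N,V}U_N)^l$ is close to $F$ and preserves $\Gamma$, hence $\Sigma$. Proposition \ref{island} concludes the proof.
\hfill$\square$

\subsection{Proof of Theorem \ref{ellipse}}

The magnification of a snake by a saddle is expressed by the following result, proved in Section 6.

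\begin{proposition}\label{rescale}
Let $P(y)=\int_0^{2\pi}w(\theta)(y+\kappa\sin^2\theta)^{-1/2}d\theta$, where $w$ is smooth, positive and $2\pi$-periodic, and $\kappa>0$. Let $\tau$ be smooth near $0$, with $\tau(0)>0$. Let $(\cK,\cQ)$ be a snake family near the origin, with $\cK=(\cK^x,\cK^y)$, such that
$$
\cQ=0,\qquad \partial_x\cQ\ne0,\qquad \partial_b\cK^y\neq0\qquad\text{at }(z,a,b)=0.
$$
Then there are constants $\mu,\nu\ne0$ and exponentially small $y_N,\sigma_N>0$, with $N\tau(y_N)=P(y_N)$ and $\sigma_N=o(y_N)$, such that in the coordinates $x=X/N$, $y=y_N+\sigma_NY$:
\begin{itemize}
\item the maps $U_N:(x,y)\mapsto(x+N\tau(y)-P(y),y)$ converge to $U$;
\item the maps $K_g$, where $g(q)=\nu\sigma_NN^{-1}V(Nq/\mu)$, are the maps $K_{N,V}$ of snake families converging to the standard one.
\end{itemize}
\end{proposition}

\noindent{\it The unperturbed billiard.} Parametrize the ellipse by $\gamma(\theta)=(a_0\cos\theta,b_0\sin\theta)$, with $c^2=a_0^2-b_0^2>0$, and let $T_0$ be its billiard map. Describe a ray by the point $\theta$ where it leaves the boundary and by the product $p_\theta$ of its unit velocity with $\gamma'(\theta)$. Then $m$ is proportional to $d\theta\,dp_\theta$. The classical first integral of $T_0$, the product of the angular momenta about the two foci, is
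$$
J=p_\theta^2-c^2\sin^2\theta .
$$
Let $\varphi^t$ be its Hamiltonian flow. For small $y>0$, the curve $\{J=y,\ p_\theta>0\}$ is a $T_0$-invariant graph over $\theta$. It is a periodic orbit of $\varphi^t$ of period $2P(y)$, where
$$
P(y)=\frac14\int_0^{2\pi}(y+c^2\sin^2\theta)^{-1/2}d\theta .
$$
The central symmetry $\iota:\theta\mapsto\theta+\pi$ acts on this curve as $\varphi^{P(y)}$.

Fix $z_*$ on the separatrix $\{p_\theta=c\sin\theta,\ 0<\theta<\pi\}$. Near $z_*$ take coordinates $(x,y)$ centered at $z_*$, with $y=J$ and $\varphi^t(x,y)=(x+t,y)$. The rays of the separatrix pass through a focus, so $\iota T_0$ maps the separatrix to itself. It has no fixed point there, since a chord through the center and a focus is the major axis. As $\iota T_0$ preserves area and $J$, it commutes with $\varphi^t$. Hence $\iota T_0=\varphi^{\tau(y)}$ on the closed curves above, where $\tau$ extends smoothly across $y=0$ and $\tau(0)\ne0$. Reversing the time of the flow if needed, we assume $\tau(0)>0$. For odd $N$ we get
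$$
T_0^N=\varphi^{N\tau(y)-P(y)}.
$$

\noindent{\it The mirror is a snake family.} We use the description of reflections in \cite{BiM}. Write an oriented line as $(\phi,p)$, where $\phi$ is the angle of its normal and $p$ its signed distance from the origin. In a table with support function $h$, the reflection with angle $\alpha\in(0,\pi)$ at the point with outer normal angle $q$ is
\begin{equation}\label{refl}
\bigl(q-\alpha,\ h(q)\cos\alpha-h'(q)\sin\alpha\bigr)\longmapsto\bigl(q+\alpha,\ h(q)\cos\alpha+h'(q)\sin\alpha\bigr).
\end{equation}
The pullbacks of $p\,d\phi$ by the two sides differ by $d(2h(q)\sin\alpha)$.

Let $h_0$ be the support function of the ellipse, and let $q_*$ be the normal angle at the base point of $z_*$. In \eqref{refl}, replace $h(q)$ and $h'(q)$ by $h_0(q)+a$ and $h_0'(q)+b$. For $z$ near $z_*$ and small $a,b$, the implicit function theorem gives $(q,\alpha)$ for which the left side is $T_0^{-1}z$. Let $\cK(z,a,b)$ be the right side, and let $\cQ=q-q_*$. If $T$ is the billiard map of $h=h_0+g(\cdot-q_*)$, then $K_g=TT_0^{-1}$ near $z_*$. This map preserves area. It is exact because the functions $2h\sin\alpha$ of the two tables agree on the rays reflected outside the perturbed arc. So we have a snake family of small range.

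We have $\partial_x\cQ\ne0$ because $\dot\theta=\pm2p_\theta\ne0$ at $z_*$. Differentiating \eqref{refl} at $a=b=0$ gives $\partial_bq=\partial_b\alpha=-1/(h_0+h_0'')$. It follows that $\partial_b\cK$ is $-2/(h_0+h_0'')$ times the $\alpha$-derivative of the right side of \eqref{refl}. Moving in this direction changes $p_\theta$ and keeps $\theta$ fixed, so $\partial_b\cK^y\ne0$. Thus Proposition \ref{rescale} applies.

\smallskip
\noindent{\it Conclusion.} For $V\in\cV_k(R)$, the function $g$ has support of length $O(1/N)$, and $\|g\|_k=O(\sigma_NN^{k-1})\to0$. So $h$ defines a table with the required closeness.

Let $z$ have $|X|,|Y|\le R$. Then $P(y)=N\tau(y)+o(1)$. For $0<i<N$, the point $T_0^iz$ is $\varphi^{i\tau}z$ if $i$ is even and $\varphi^{P+i\tau}z$ if $i$ is odd. For large $N$, these times are at distance at least $\tau(0)$ from $2P\Z$. The invariant curve is a graph over $\theta$, with speed bounded below near $z_*$. Hence these $N-1$ reflections take place at a definite distance from the base point of $z_*$, and they miss the perturbed arc. Therefore $T^Nz=K_gT_0^Nz=K_{N,V}U_Nz$.
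\hfill$\square$

\section{Geodesic flows on the sphere}

\noindent{\it Proof of Theorem \ref{B}:}
We identify an oriented great circle with its pole $n\in S^2$. The symplectic form on great circles is then the area form. We change the round metric in two disjoint regions. A cap will create a saddle connection, and a lens will produce the snakes.

\smallskip
\noindent{\it The cap.} Recall the sphero-conical coordinates $-1\le\lambda\le0\le\mu\le1$, which are the roots $t$ of
$$
\frac{x_1^2}{t+1}+\frac{x_2^2}{t}+\frac{x_3^2}{t-1}=0 .
$$
The cap $\{x_3>0,\ \mu\le1/2\}$ is a convex spherical ellipse. On its annulus $1/4\le\mu\le1/2$, the round metric has the classical Liouville form $(A(u)+B(v))(du^2+dv^2)$, where $A=\mu$, $B=-\lambda$ and $v$ is an angular variable. Along the unit speed geodesic with pole $n$,
$$
A(u)-p_u^2=p_v^2-B(v)=J(n),\qquad\text{where } J(n)=n_3^2-n_1^2 .
$$
Replace $du^2$ by $(1+\eps\beta(u))^2du^2$, where $\beta\ge0$ is a nonzero bump function supported inside the annulus and $\eps>0$ is small.

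Up to a time change, the new geodesics are the zero energy orbits of the Hamiltonian
$$
\bigl(p_u^2(1+\eps\beta)^{-2}-A(u)\bigr)+\bigl(p_v^2-B(v)\bigr).
$$
The motion of $(v,p_v)$ is the Hamiltonian flow $\varphi^t$ of $J$, whatever $\eps$ is. A geodesic with $J$ near $0$ crosses the annulus twice, and the two crossings together last longer than before by
$$
\tau(J)=\eps\int\beta(u)\,(A(u)-J)^{-1/2}du>0 .
$$
So a geodesic that arrives at the cap along the great circle $n$ leaves it along $E(n)=\varphi^{\tau(J)}(n)$.

For small $y>0$, the curve $\{J=y,\ n_3>0\}$ is a periodic orbit of $\varphi^t$. Using $n_3$ and the longitude as coordinates, one finds that its period is
$$
P(y)=\frac12\int_0^{2\pi}\bigl((1+\sin^2\theta)(y+\sin^2\theta)\bigr)^{-1/2}d\theta .
$$
As $y\to0$, these curves tend to the cycle $\{n_3=|n_1|\}$, formed by two half circles joining the saddles $\pm e_2$. The half turn $\iota$ about $e_3$ exchanges the half circles and acts on the closed curves as $\varphi^{P/2}$. Fix a regular point $n_*$ of the cycle, and take coordinates $(x,y)$ centered at $n_*$ as in the previous section.

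\smallskip
\noindent{\it The lens.} Take a small round disc of radius $r_0$, disjoint from the cap, whose center $p$ is close to the great circle $n_*$. Let $\ell(n)=\langle n,p\rangle$ be the angular momentum about $p$. Choosing $p$ generically, on the proper side of the circle, we have
$$
0<\ell_0:=\ell(n_*)<\sin r_0,\qquad \{\ell,J\}(n_*)\ne0,\qquad |\ell(e_2)|\ne\ell_0 .
$$
In polar coordinates about $p$, use the metric
$$
(1+\omega)^2dr^2+\sin^2r\,d\theta^2,\qquad \omega=t\sqrt{1-t}\,f(t),\quad t=\sin^2r,
$$
where $f$ is small and smooth, and vanishes for $t$ near and above $\sin^2r_0$. This metric is smooth at $p$. By Clairaut's relation, a geodesic with momentum $\ell$ leaves the disc along its original great circle rotated about $p$ by the angle
$$
2\int_{\sin r>|\ell|}\frac{\omega\,\ell\,dr}{\sin r\sqrt{\sin^2r-\ell^2}}=\ell\int_{\ell^2}^\infty\frac{f(t)\,dt}{\sqrt{t-\ell^2}} .
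$$
Given $g$ with small support near $0$, let $\Delta(u)=g'(\sqrt u-\ell_0)/\sqrt u$ and
$$
f(t)=-\frac2\pi\int_0^\infty\Delta'(t+s^2)\,ds .
$$
By Abel's inversion formula, the angle above equals $\ell\Delta(\ell^2)$. Thus the lens acts on great circles as the time-one map $K_g$ of the Hamiltonian $g(|\ell|-\ell_0)$, and it changes the metric by $O(\|g\|_{k+2})$ in $C^k$.

Near $n_*$ this is a snake family: $\cK(n,a,b)$ is $n$ rotated about $p$ by the angle $b$, and $\cQ=\ell-\ell_0$. It is exact because the Hamiltonian vanishes at the endpoints of the paths in Definition \ref{family}. Both nondegeneracy conditions in Proposition \ref{rescale} reduce to $\{\ell,J\}(n_*)\ne0$.

\smallskip
\noindent{\it Conclusion.} Between two visits to the cap, a geodesic crosses the lens at most once. So the Poincar\'e map on the vectors entering the cap with $J$ near $0$ is $T=K_gE$.

The set $\{|\ell|=\ell_0\}$ meets the cycle in a finite set $Z$ of regular points. Each of them has the form $\varphi^t(n_*)$ or $\iota\varphi^t(n_*)$. Choose the small number $\eps$ so that none of the nonzero times $t$ arising in this way belongs to $\frac12\tau(0)\Z$.

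Apply Proposition \ref{rescale} with $N$ odd, and let $n$ have $|X|,|Y|\le R$. Then $P(y)=N\tau(y)+o(1)$. As $N\to\infty$, the points $E^in$ with $0<i<N$ can therefore accumulate only on the saddles, on the points $\varphi^{j\tau(0)}(n_*)$ with $j\in\Z\setminus\{0\}$, and on the points $\iota\varphi^{(j+1/2)\tau(0)}(n_*)$ with $j\in\Z$. None of these lies in $Z$. The support of $g$ shrinks to $0$, so for large $N$ the lens does not deflect these circles. Hence $T^N=K_{N,V}U_N$ on $[-R,R]^2$.

Theorem \ref{plane}, with $k+2$ in place of $k$, gives a periodic region $\Sigma$ of the section with positive exponents. Its saturation by the flow has positive Liouville measure and bounded return times. By Pesin's formula the entropy is positive. Finally, $\eps$ is arbitrarily small and $\|g\|_{k+2}\to0$ as $N\to\infty$, so the metric is as $C^k$ close to the round one as we wish.
\hfill$\square$

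\medskip
\noindent{\it Proof of Corollary \ref{C}:}
A metric $C^2$ close to the round one has positive curvature. By the solution of Weyl's problem \cite{Ni}, every $C^\infty$ metric of positive curvature on $S^2$ is induced by a $C^\infty$ embedding onto a convex surface in $\R^3$.
\hfill$\square$

\section{Proofs of Propositions \ref{island} and \ref{words}}

These two results are essentially contained in \cite{BT} and \cite{T}. We prove the versions that we need.

\medskip
\noindent{\it Proof of Proposition \ref{island}:}
The matrix $A=\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$ acts on $\mathbb T^2/\{\pm1\}$, which is a flat sphere with four cone points, and it fixes these points. Near each of them use the coordinates $\rho=r^2/2$ and $\theta\in\R/\pi\Z$, where $(r,\theta)$ are polar coordinates. The area form is $d\rho\wedge d\theta$. Since $A$ is symmetric and positive, near $\rho=0$ it is the time-one map of a Hamiltonian $\rho\,w(\theta)$.

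Replace each cone point by the disc $-1\le\rho\le0$, whose center is $\rho=-1$. On this disc use the time-one map of $\zeta(\rho)\rho\,w(\theta)$, where $\zeta=1$ near $0$ and $\zeta=0$ for $\rho\le-1/2$. We get a smooth area preserving diffeomorphism of a sphere, equal to the identity near the four centers. By Moser's theorem on area forms, the complement of one center is symplectomorphic to an open plane disc. Extending by the identity gives $F$. Let $\Sigma$ be the complement of the four open discs $\{\rho<0\}$.

Let $G:\Sigma\to\Sigma$ be $C^2$ close to $F$. Near the boundary, $G(\rho,\theta)=(\rho\,b(\rho,\theta),a(\rho,\theta))$, where $b>0$ and $a,b$ are $C^1$ close to the corresponding functions for $F$. In the flat orthonormal coframe $(dr,r\,d\theta)$,
$$
DG=\sqrt b\begin{pmatrix}1+\rho b_\rho/b& b_\theta/(2b)\\ 2\rho a_\rho& a_\theta\end{pmatrix}.
$$
Hence, in the flat Cartesian frames, $DG$ is uniformly close to $\pm A$ on the whole interior of $\Sigma$. So it preserves a constant cone around the expanding direction of $A$, and at least doubles the flat length of the vectors in that cone. Almost every orbit returns infinitely often to a compact subset of the interior, where the flat and smooth norms are comparable. Thus $\chi\ge\log2$ almost everywhere.
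\hfill$\square$

\medskip
\noindent{\it Proof of Proposition \ref{words}:}
The word $Z=S_{-x^2/2}U$ is the map $(x,y)\mapsto(x+y,-x)$, so $Z^6=\mathrm{Id}$. Therefore $S_V=(S_{V-x^2/2}U)Z^5$ and $U^{-1}=Z^5S_{-x^2/2}$ are words, and the words form a group. The linear snakes and their conjugates by $U$ are two different unipotent one-parameter groups, so they generate $SL(2,\R)$. The flow of a function of a linear form is a linear conjugate of some $S_{tV}$. In particular, translations are words.

It remains to approximate a diffeomorphism $\Phi$ with $\Phi(0)=0$ and $D\Phi(0)=\mathrm{Id}$. The isotopy $\Phi(tz)/t$ joins the identity to $\Phi$ and preserves area, so it is generated by a Hamiltonian $H_t$. Powers of linear forms span the polynomials. Hence, on any disc and in any $C^k$ norm, $H_t$ is uniformly approximated by sums $\sum_ic_i(t)\ell_i^{d_i}$ with continuous $c_i$ and linear $\ell_i$. By the Lie--Trotter formula, the time-one map of such a sum is a limit, with its derivatives, of products of flows of the individual terms. These products are words.
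\hfill$\square$

\section{Gluing curves with snakes: proof of Proposition \ref{glue}}

A snake that moves one arc of a closed curve must also move another, because a line crosses the curve at least twice. We will arrange that the unwanted displacement is spread over longer arcs. This contracts its high derivatives. The low frequencies are then removed with the parameter $\xi$.

Take area preserving coordinates $(s,r)$ near $\Gamma$, with $\Gamma=\{r=0\}$, so that $s$ ranges over four circles. We identify a small function $w(s)$ with its graph. An equality between integrals is meant to hold on each circle. Thus $\int w=0$ says that each component of the graph encloses the same area as the corresponding component of $\Gamma$.

\subsection{Choice of the maps $\Phi_j$}

Fix $s_0\in\Gamma$. By Sard's theorem, some line through $s_0$ is everywhere transverse to $\Gamma$. Send it to the $y$-axis by a rigid motion. Then compose with an area preserving map $(x,y)\mapsto(x/f'(y),f(y))$, where $f$ is an increasing diffeomorphism of $\R$. Let $\pi$ be the first coordinate of the resulting map, and let $\pi_s$ be its derivative along $\Gamma$. We may prescribe $f'$ at the finitely many crossings of $\Gamma$ with the axis. So we can arrange that $1<|\pi_s|<2$ at $s_0$ and $0<|\pi_s|<1/4$ at the other crossings.

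By continuity and compactness we obtain maps $\Phi_j$ with first coordinates $\pi_j$, compact intervals $I_j$, and open arcs $\Lambda_j$ covering $\Gamma$, for $1\le j\le m$, with the following properties. The part of $\Gamma$ lying over an interval slightly larger than $I_j$ is a finite disjoint union of arcs. Each is mapped diffeomorphically by $\pi_j$ onto that interval. One of them, the {\it main arc}, contains $\overline{\Lambda_j}$ and satisfies $1<|(\pi_j)_s|<2$, and $\pi_j(\overline{\Lambda_j})\subset\operatorname{int}I_j$. On the other arcs, $|(\pi_j)_s|<1/4$.

For a small $\psi$ supported in $I_j$, the map $K_{j,\psi}$ is the identity near the rest of $\Gamma$. So near $\Gamma$ we can write
$$
K_{j,\psi}=M_{j,\psi}L_{j,\psi},
$$
where $M_{j,\psi}$ acts only near the main arc and $L_{j,\psi}$ only near the other arcs. By exactness, both factors preserve the integral of a graph.

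\subsection{The action of a snake on a graph}

Put $\kappa=2^{1/(2m+1)}$.

\begin{lemma}\label{graph}
Let the $j$-th family be $C^2$ close enough to its model. Consider smooth functions $w,\tilde w$ that are small in $C^1$, and $\psi$ supported in $I_j$ and small in $C^2$.
\begin{itemize}
\item[(a)] If $\tilde w=L_{j,\psi}^{\pm1}(w)$, then $\|\tilde w\|_i\le C(\|w\|_i+\|\psi\|_{i+1})$ for $i=0,1$. For $i\ge2$,
\begin{equation}\label{L}
|\tilde w|_i\le2\kappa^i|w|_i+(\kappa/4)^i|\psi|_{i+1}+C_i(\|w\|_{i-1}+\|\psi\|_i).
\end{equation}
\item[(b)] If $w=\tilde w$ outside $\Lambda_j$ and $\int w=\int\tilde w$, then $M_{j,\psi}(w)=\tilde w$ for some $\psi$ supported in $I_j$ and depending continuously on $(w,\tilde w)$. It satisfies $\|\psi\|_1\le C|\tilde w-w|_0$ and $\|\psi\|_2\le C(\|w\|_1+\|\tilde w\|_1)$. For $i\ge2$,
\begin{equation}\label{M}
|\psi|_{i+1}\le3\kappa^i(|w|_i+|\tilde w|_i)+C_i(\|w\|_{i-1}+\|\tilde w\|_{i-1}).
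\end{equation}
\end{itemize}
The smallness required does not depend on $i$. The constant $C_i$ depends only on $i$, on a bound for the norms that it multiplies, and on the $C^{i+1}$ norm of the family.
\end{lemma}

\noindent{\it Proof:}
We work over one arc and drop the index $j$. We write $o(1)$ for quantities, independent of $i$, that the hypotheses make as small as we wish. The relation $K_\psi(w)=\tilde w$ means that corresponding values $s,\tilde s,q$ satisfy
\begin{equation}\label{rel}
(\tilde s,\tilde w(\tilde s))=\cK(z,a,b),\qquad q=\cQ(z,a,b),
\end{equation}
with $z=(s,w(s))$, $a=\psi(q)$ and $b=\psi'(q)$. At these points the first derivatives of $\cK$ and $\cQ$ are within $o(1)$ of their model values along $\Gamma$, which are
\begin{equation}\label{model}
\cK_z=\mathrm{Id},\quad \cK_a=0,\quad \cK_b=(-\pi_r,\pi_s),\qquad \cQ_z=(\pi_s,\pi_r),\quad \cQ_a=\cQ_b=0 .
\end{equation}

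{\it Low derivatives.} Since $\cK(z,0,0)=z$, we have $\|K_\psi-\mathrm{Id}\|_i\le C\|\psi\|_{i+1}$ for $i=0,1$. This gives the first claim in (a).

For (b), regard $q$ and $a$ as given. By \eqref{model} and $\pi_s\neq0$, the implicit function theorem solves \eqref{rel} for $(s,\tilde s,b)$. We get $b=\Theta(q,a)$, where
$$
\partial_a\Theta=o(1),\qquad \Theta(q,0)=\bigl(1/\pi_s+o(1)\bigr)(\tilde w-w)(s_q),
$$
and $s_q$ is defined by $\cQ((s_q,w(s_q)),0,0)=q$. Differentiating \eqref{rel} in $q$ also gives $|\partial_q\Theta|\le C(\|w\|_1+\|\tilde w\|_1+|a|+|b|)$. Note that $\Theta(q,0)=0$ near the endpoints of $I$.

Let $\psi$ solve $\psi'=\Theta(q,\psi)$ and vanish at the left endpoint of $I$. Gronwall's inequality gives the stated bounds on $\|\psi\|_1$ and $\|\psi\|_2$. The value of $\psi$ at the right endpoint is
$$
\pm\textstyle\int(\tilde w-w)\,ds+o(1)\,|\tilde w-w|_0 .
$$
We must show that it is zero. Fix a bump function $\beta$ in $\Lambda$ with $\int\beta=1$, and repeat the construction with $\tilde w+t\beta$ in place of $\tilde w$, for $|t|\le|\tilde w-w|_0$. The end value is now $\pm t+o(1)|\tilde w-w|_0$, so it vanishes for some $t$. For this $t$ the solution is supported in $I$, and $M_\psi(w)=\tilde w+t\beta$. Since $M_\psi$ preserves integrals, $t=0$. Continuity follows from the continuous dependence of solutions of differential equations.

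{\it High derivatives.} Let $t$ be any one of $s,\tilde s,q$, and regard the other two as functions of $t$. Differentiating \eqref{rel} once gives
$$
d\tilde s/ds=1+o(1),\qquad dq/ds=\pi_s+o(1).
$$
Now differentiate $i\ge2$ times, and put
$$
Z=w^{(i)}(s)\Bigl(\frac{ds}{dt}\Bigr)^i,\qquad \tilde Z=\tilde w^{(i)}(\tilde s)\Bigl(\frac{d\tilde s}{dt}\Bigr)^i,\qquad B=\psi^{(i+1)}(q)\Bigl(\frac{dq}{dt}\Bigr)^i .
$$
Set aside the terms involving only $\psi$ and derivatives of order less than $i$ of $s,\tilde s,q,w,\tilde w,\psi'$. What remains is a linear system whose coefficients do not depend on $i$. By \eqref{model}, and since $w',\tilde w',\psi',\psi''$ are small, these coefficients are within $o(1)$ of those of
$$
\tilde s^{(i)}=s^{(i)}-\pi_rB,\qquad q^{(i)}=\pi_ss^{(i)}+\pi_rZ,\qquad \tilde Z=Z+\pi_sB .
$$
One of $s^{(i)},\tilde s^{(i)},q^{(i)}$ is zero, so the first two equations determine the other two. Substituting in the third equation,
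\begin{equation}\label{top}
\tilde Z=(1+o(1))Z+(\pi_s+o(1))B+R_i .
\end{equation}
By induction on $i$, the remainder $R_i$ is a smooth function of $s$, of the $(i-1)$-jets of $w$ and $\tilde w$, and of the $i$-jet of $\psi$. It vanishes when these jets vanish, as one sees by taking $w=\tilde w=\psi=0$. Hence
$$
|R_i|\le C_i(\|w\|_{i-1}+\|\tilde w\|_{i-1}+\|\psi\|_i).
$$

For (a), take $t=\tilde s$ (or $t=s$ for the inverse map). The ratio of $ds$ and $d\tilde s$ lies between $1/\kappa$ and $\kappa$, and $|dq/dt|\le\kappa/4$. For (b), take $t=q$. Then $|ds/dq|$ and $|d\tilde s/dq|$ are at most $\kappa$, and $|\pi_s|>1$. In both cases the lower derivatives of the unknown function are bounded by induction, and \eqref{top} gives \eqref{L} and \eqref{M}.
\hfill$\square$

\subsection{The fixed point argument}

{\it Step 1: a smoothing operator.} Let $n\ge2$ and $\alpha>0$. We claim that there are powers of linear forms $H_1,\dots,H_d$ and linear functionals $\xi_i(v)$, continuous for the $C^0$ norm, such that $\Pi v=\sum_i\xi_i(v)\,(H_i|\Gamma)'$ satisfies
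\begin{equation}\label{Pi}
|v-\Pi v|_0\le\alpha|v|_n,\qquad |\Pi v|_n\le2|v|_n\qquad\text{whenever }\textstyle\int v=0 .
\end{equation}
Indeed, a Fej\'er mean of high order on each circle has these properties, with $\alpha/2$ and $1$ in place of $\alpha$ and $2$. It involves finitely many trigonometric functions of zero mean. By the Weierstrass theorem, each of them is approximated in $C^n$ by functions $(H|\Gamma)'$ with $H$ a polynomial. Finally, polynomials are combinations of powers of linear forms.

With these $H_i$, the curve $\Psi_\xi F(\Gamma)=\Psi_\xi(\Gamma)$ is the graph of $\sum_i\xi_i(H_i|\Gamma)'+O(|\xi|^2)$, in the $C^n$ norm.

\smallskip
{\it Step 2: the map.} Fix a partition of unity $\zeta_j$ on $\Gamma$, with $\zeta_j$ supported in $\Lambda_j$. Given a small $\psi=(\psi_1,\dots,\psi_m)$, write $L_j=L_{j,\psi_j}$ and define
$$
v=(L_m\cdots L_1)^{-1}(\Gamma),\qquad u=G_{\xi(v)}(\Gamma).
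$$
Both functions have zero integral. Let $E$ be the primitive of $v-u$ with zero mean. Put
$$
u_j=u+\sum_{i\le j}(\zeta_iE)',\qquad w_j=L_j\cdots L_1(u_{j-1}),\qquad \tilde w_j=L_j\cdots L_1(u_j),
$$
so that $u_0=u$, $u_m=v$ and $\tilde w_m=0$. The functions $w_j$ and $\tilde w_j$ have zero integral. They agree outside $\Lambda_j$, because the $L_i$ are close to the identity. Lemma \ref{graph}(b) therefore gives $\hat\psi_j$ with $M_{j,\hat\psi_j}(w_j)=\tilde w_j$.

Suppose that $\hat\psi=\psi$. Then $K_{1,\psi_1}(u)=\tilde w_1$, and $K_{j,\psi_j}(\tilde w_{j-1})=M_{j,\psi_j}(w_j)=\tilde w_j$ for $j>1$. So $K_{m,\psi_m}\cdots K_{1,\psi_1}G_{\xi(v)}(\Gamma)=\Gamma$. It is thus enough to find a small fixed point of the map $\psi\mapsto\hat\psi$.

\smallskip
{\it Step 3: estimates.} Norms of $\psi$ are maxima over $j$. Applying \eqref{L} $m$ times gives, for $i\ge2$,
\begin{equation}\label{v}
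|v|_i\le C_0\kappa^{mi}4^{-i}|\psi|_{i+1}+C_i\|\psi\|_i .
\end{equation}
Next, $|u_j|_i\le2|u|_i+|v|_i+C_i\|v-u\|_{i-1}$. We apply \eqref{L} at most $m$ more times, and then \eqref{M}. Since $\kappa^{2m+1}=2$, we obtain
\begin{equation}\label{hat}
|\hat\psi|_{i+1}\le C_0\,2^{-i}|\psi|_{i+1}+C_0\kappa^{(m+1)i}|u|_i+C_i(\|\psi\|_i+\|u\|_{i-1}).
\end{equation}
The important point is that $C_0$ depends only on $m$. The $L_j$ are $C^1$ close to the identity, so we also have
\begin{equation}\label{low}
\|\hat\psi\|_1\le C\max_j|\tilde w_j-w_j|_0\le C|v-u|_0 .
\end{equation}

\smallskip
{\it Step 4: an invariant compact convex set.} Fix $n\ge k$ with $(C_0+2C_0^2)2^{-n}\le1/4$. We will choose, in this order, small numbers $\gamma$, $\alpha\le\gamma$ and $\eps$, and then the closeness of the data. Below, $C$ denotes constants that may depend on $n$ but not on these choices. Suppose that
\begin{equation}\label{set}
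\|\psi\|_1\le\gamma\eps,\qquad |\psi|_{n+1}\le\eps .
\end{equation}
By the interpolation inequality, $\|\psi\|_n\le C\gamma^{1/n}\eps$. Lemma \ref{graph}(a) and \eqref{v} give $|v|_0\le C\gamma\eps$ and $|v|_n\le C\eps$.

Once $\alpha$ is fixed, so are the $H_i$, and $|\xi(v)|=O(\eps)$. By Step 1, if $\eps$ is small and $G_\xi$ is close enough to $\Psi_\xi F$, then $\|u-\Pi v\|_n\le\alpha\eps$. Together with \eqref{Pi}, this gives
$$
|v-u|_0\le C\alpha\eps,\qquad |u|_0\le C\gamma\eps,\qquad |u|_n\le2|v|_n+\alpha\eps .
$$
Interpolating again, $\|u\|_{n-1}\le C\gamma^{1/n}\eps$. In particular, all the functions in Step 2 are small enough for Lemma \ref{graph}. Now \eqref{v}, \eqref{hat} and \eqref{low} yield
$$
|\hat\psi|_{n+1}\le\eps/4+C\gamma^{1/n}\eps,\qquad \|\hat\psi\|_1\le C\alpha\eps .
$$
Choose $\gamma$ with $C\gamma^{1/n}\le1/2$, and then $\alpha$ with $C\alpha\le\gamma$. With these choices, $\hat\psi$ satisfies \eqref{set}. Neither choice depends on $\eps_0$. Take $\eps$ so small that \eqref{set} also implies $\|\psi\|_k\le\eps_0$ and $|\xi(v)|\le\eps_0$.

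Now let $i>n$. The function $u$ belongs to a continuous family with a compact set of parameters, so it is bounded in $C^i$ independently of $\psi$. Hence \eqref{hat} gives
$$
|\hat\psi|_{i+1}\le\tfrac12|\psi|_{i+1}+A_i,
$$
where $A_i$ depends only on the data and on a bound for $\|\psi\|_i$. Defining the $A_i$ inductively, we see that the conditions \eqref{set}, together with $|\psi|_{i+1}\le2A_i$ for all $i>n$, are preserved by $\psi\mapsto\hat\psi$.

These conditions define a nonempty compact convex subset of the Fr\'echet space of $m$-tuples of $C^\infty$ functions supported in the $I_j$. The map $\psi\mapsto\hat\psi$ is continuous on it. By the Schauder--Tychonoff theorem it has a fixed point, and Proposition \ref{glue} follows.
\hfill$\square$

\section{Snakes near a saddle connection: proof of Proposition \ref{rescale}}

Differentiate $P$ under the integral, and substitute $\theta=\theta_0+\sqrt y\,t$ near $\theta_0=0$ and $\theta_0=\pi$. By dominated convergence, $y^iP^{(i)}(y)$ has a finite limit as $y\to0^+$ for every $i\ge1$, and $yP'(y)\to-c$ for some $c>0$. In particular, $P(y)\sim c\log(1/y)$.

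Let $\Delta_N=N\tau-P$, and fix $y_0>0$ such that $\tau>0$ on $[0,y_0]$. For large $N$, the function $\Delta_N$ is positive at $y_0$ and tends to $-\infty$ at $0$. So it has a zero $y_N\in(0,y_0)$. Since $P(y_N)=N\tau(y_N)$, we have $\log(1/y_N)\sim N\tau(0)/c$. Thus $y_N$ is exponentially small, and $\Delta_N'(y_N)\sim c/y_N$. Put
$$
\sigma_N=\frac{1}{N\Delta_N'(y_N)}\sim\frac{y_N}{cN}.
$$

In the new coordinates, $U_N(X,Y)=(X+N\Delta_N(y_N+\sigma_NY),Y)$. The function $N\Delta_N(y_N+\sigma_NY)$ has value $0$ and derivative $1$ at $Y=0$. For $i\ge2$ and bounded $Y$, its $i$-th derivative is $O(N\sigma_N^iy_N^{-i})=O(N^{1-i})$. Hence $U_N\to U$.

For the snakes, let $\mu=\partial_x\cQ(0)$ and $\nu=\mu/\partial_b\cK^y(0)$. Write $q=\mu\bar q/N$, $\bar a=V(\bar q)$ and $\bar b=V'(\bar q)$. Then
$$
a=g(q)=\nu\sigma_N\bar a/N,\qquad b=g'(q)=\nu\sigma_N\bar b/\mu .
$$
Since $\cK(z,0,0)=z$, we can write $\cK=z+a\,f_1+b\,f_2$, where $f_1,f_2$ are smooth and $f_2(0)=\partial_b\cK(0)$. The rescaled family is therefore
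\begin{align*}
\cQ_N&=(N/\mu)\,\cQ,\\
\cK_N^X&=X+\nu\sigma_N\bar a\,f_1^x+\nu N\sigma_N\bar b\,f_2^x/\mu,\\
\cK_N^Y&=Y+\nu\bar a\,f_1^y/N+\nu\bar b\,f_2^y/\mu,
\end{align*}
where $\cQ,f_1,f_2$ are evaluated at $(X/N,\ y_N+\sigma_NY,\ a,\ b)$. Since $Ny_N$ and $N\sigma_N$ tend to $0$, we get $\cQ_N\to X$ and $\cK_N\to(X,Y+\bar b)$, with all derivatives, on compact sets.

For $V\in\cV_2(R)$, both $\|g\|_2$ and the length of the support of $g$ tend to $0$ uniformly. So the ranges tend to infinity. Contraction, preservation of area and exactness are unaffected by these affine changes of coordinates. This completes the proof.
\hfill$\square$

\end{document}
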